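\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{proposition}{Proposition}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Finite-Time Blow-Up for the Fractional Nonlinear Schr\"odinger Equation:\\ Non-Radial Data and the Mass-Critical Power}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that negative energy forces finite-time blow-up for the focusing fractional nonlinear Schr\"odinger equation (FNLSE) of order $\alpha\in(1,2)$ in two regimes. The first result assumes no symmetry. It applies to data with a finite spatial moment, in every dimension, under explicit conditions on $\alpha$ and on the power $p$. These conditions hold for all $p\geq 1+\frac4d$ when $d\geq2$ and $\alpha>\frac43$. The second result concerns the mass-critical power and holds for every $\alpha\in(1,2)$. It applies to radial data of any mass when $d\geq2$, and to even data up to an explicit mass above that of the ground state when $d\geq1$. Both proofs rely on phase-space inequalities that yield a superlinear differential inequality for a virial. As a consequence, the solutions of the discrete equation focus without bound in a fixed time as the mesh size tends to zero.
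\end{abstract}

\noindent\textbf{Mathematics Subject Classification.} 35B44, 35Q55, 35R11, 37K60

\section{Introduction.}

Lattices of nonlinear oscillators with algebraically decaying coupling arise in photonics and in models of energy transport along molecules. When the excitation varies slowly from site to site, such a lattice is approximated by a Schr\"odinger equation with a fractional Laplacian. This approximation has been justified in one dimension \cite{KLS,HY}, in two dimensions by Choi and Aceves \cite{CA}, and in three dimensions \cite{Wang}.

The two models differ in a basic way. A solution on the lattice exists for all time, since no site can hold more than the total mass. A solution of the focusing continuum equation may collapse. Choi and Aceves point to collapse as the obstacle to extending their approximation in time, and they end by asking how it relates to highly localized states of the lattice. To approach either question, one has to know which data collapse.

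For the classical nonlinear Schr\"odinger equation, the basic answer is Glassey's theorem \cite{Glassey}: at or above the mass-critical power, every solution of finite variance and negative energy blows up in finite time. Simulations indicate that the fractional equation also collapses at these powers \cite{KSM}. However, the known criterion \cite{BHL} needs radial symmetry, which a lattice does not have. It also excludes dimension one and the mass-critical power. This paper proves blow-up beyond each of these three restrictions.

\section{Statement of the problem.}

Let $d\geq1$, $1<\alpha<2$ and $p>1$. We study the focusing FNLSE
\begin{equation}\label{eq}
i\partial_tu=(-\Delta)^{\frac\alpha2}u-|u|^{p-1}u,\qquad u(x,0)=u_0(x),\quad x\in\R^d,
\end{equation}
which is the continuum limit of
\begin{equation}\label{deq}
i\dot u_h=(-\Delta_h)^{\frac\alpha2}u_h-|u_h|^{p-1}u_h,\qquad u_h(0)=d_hu_0 .
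\end{equation}
Here $\Delta_h$ is the nearest-neighbor Laplacian on $h\Z^d$, and $d_hu_0(x)$ is the average of $u_0$ over $x+[0,h)^d$. Write
\[
M(f)=\|f\|_2^2,\quad K(f)=\||\nabla|^{\frac\alpha2}f\|_2^2,\quad V(f)=\|f\|_{p+1}^{p+1},\quad E(f)=\frac{K(f)}2-\frac{V(f)}{p+1},
\]
and
\[
\delta=\frac{d(p-1)}2-\alpha .
\]
The equation is mass-critical if $\delta=0$ and mass-supercritical if $\delta>0$. The problem is to decide whether $\delta\geq0$ and $E(u_0)<0$ force a finite time of existence.

Boulenger, Himmelsbach and Lenzmann \cite{BHL} proved that they do for radial solutions when $d\geq2$, $\delta>0$, $p<1+2\alpha$, and $p$ is at most energy-critical. For radial solutions with $d\geq2$ and $\delta=0$ they obtained an alternative: either the solution blows up in finite time, or $K(u(t))\gtrsim t^\alpha$. Without symmetry, Dinh \cite{Dinh2} obtained an alternative between finite-time blow-up and unboundedness along a sequence of times. Lan \cite{Lan} proved finite-time blow-up for $d=1$ and $\delta=0$ when $\alpha$ is close to $2$ and the mass is close to that of the ground state. For $\alpha=1$, minimal mass blow-up solutions were constructed in \cite{KLR}, and radial blow-up with a Hartree nonlinearity was proved in \cite{FrL}.

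The difficulty can be seen in Glassey's argument. For every $\alpha$, the virial $A(u)=\im\int\bar u\,x\cdot\nabla u\,dx$ satisfies
\begin{equation}\label{virial}
\frac{d}{dt}A(u)=d(p-1)E-\delta K(u).
\end{equation}
When $\alpha=2$, $A$ is a multiple of the derivative of the variance, and the variance cannot become negative. When $\alpha<2$, the virial still measures the momentum $\xi$, but mass moves with the velocity $\alpha|\xi|^{\alpha-2}\xi$. A solution can therefore spread out while its mean momentum points inward.

Our first idea is to quantify this defect. Let $m=\frac{\alpha}{\alpha-1}$, and let $X$ be the radius of the solution as measured by its $m$-th moment. We bound the product of the inward virial $-A$ and the expansion rate $X'/X$ by a multiple of $K$. The constant is explicit and of order $(2-\alpha)^2$. Together with \eqref{virial}, this shows that $X$ grows at most like a small power of $-A$. Since $-A\lesssim XK^{1/\alpha}$, \eqref{virial} then becomes a superlinear differential inequality.

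When $\delta=0$, the term $\delta K$ is absent. Our second idea is to recover a weighted form of it. We replace $x$ in the virial by a bounded vector field whose derivative differs from the identity by about $|x|^\alpha$ near the origin. With this exponent, the kinetic energy gained controls the $\alpha$-th power of the virial, while all localization errors are bounded by the mass.

Several ingredients come from earlier work. Truncated virials are due to Ogawa and Tsutsumi \cite{OT}. A superlinear inequality for the virial was used for radial supercritical solutions in \cite{BHL}. The kinetic term produced by truncation was exploited in \cite{CF} for the classical equation with an inhomogeneous nonlinearity. Our localization formula is of the type in \cite{LY}, and the improvement of a sharp constant by the size of a group orbit is familiar from \cite{HV}.

The results and the main propositions are stated in Section \ref{s3}. The theorems are deduced from the propositions in Section \ref{s4}. The propositions are proved in Section \ref{s5}, and Section \ref{s6} lists the cases that remain open.

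\section{Main results.}\label{s3}

The Fourier transform is unitary and $\langle f,g\rangle=\int f\bar g$. Implicit constants may depend on $d,\alpha,p$. A \emph{solution} on $[0,T)$ is a function $u\in C([0,T);H^{\frac\alpha2}\cap L^{p+1})$ that satisfies \eqref{eq} in distributions, conserves $M$ and $E$, and has
\[
\int_0^{T'}\|u(t)\|_\infty^{p-1}dt<\infty\quad\text{for all }T'<T .
\]
Solutions are unique, by Gronwall's inequality in $L^2$. The local theory produces solutions in this class.

\begin{lemma}\label{lwp}
Suppose $\alpha>\frac d2$ and $\frac d2-\frac\alpha{p-1}<\frac\alpha2$. Every $u_0\in H^{\frac\alpha2}$ has a solution on a maximal interval $[0,T_e)$. If $T_e<\infty$, then $K(u(t))\to\infty$ as $t\to T_e-$.
\end{lemma}
\begin{proof}
See \cite{HS,Dinh1}. For $d=1$ the contraction argument needs only $H^{\frac\alpha2}\hookrightarrow L^\infty$.
\end{proof}

The two theorems below apply to every solution, whether or not the hypotheses of Lemma \ref{lwp} hold. Define
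\begin{equation}\label{const}
m=\frac\alpha{\alpha-1},\qquad
\gamma_\alpha=\max_{s\geq0}\frac{\sinh\big((\frac2\alpha-1)s\big)}{\cosh s},\qquad
\delta_\alpha=\frac{\alpha^2\gamma_\alpha^2}{\alpha-1},
\end{equation}
and let $\Sigma=\{f\in H^{\frac\alpha2}:|x|^{\frac m2}f\in L^2\}$.

\begin{theorem}\label{thmA}
Let $d\geq1$, $m<d+2\alpha$ and $\delta>\delta_\alpha$. If $u$ is a solution on $[0,T)$ with $u_0\in\Sigma$ and $E(u_0)<0$, then $T<\infty$.
\end{theorem}

\begin{remark}
Let $\alpha>\frac43$, so that $\nu=\frac2\alpha-1<\frac12$. Then $\sinh\nu s\leq2\nu\sinh\frac s2$ and $\cosh s=1+2\sinh^2\frac s2\geq2\sqrt2\sinh\frac s2$ for $s\geq0$. Hence
\[
\delta_\alpha\leq\frac{(2-\alpha)^2}{2(\alpha-1)}<2-\alpha .
\]
Theorem \ref{thmA} therefore covers all $p\geq1+\frac4d$, which is the range of Glassey's theorem, if $d\geq2$ and $\alpha>\frac43$, or if $d=1$ and $\alpha>\frac{1+\sqrt3}2$. In particular it covers every focusing equation in \cite[Theorem 3.1]{CA} with $\alpha>\frac43$, including the cubic one. In that setting the data of negative energy form an open subset of $\Sigma$, so collapse persists under non-symmetric perturbations.
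\end{remark}

Now let $p=1+\frac{2\alpha}d$. The sharp Gagliardo--Nirenberg inequality \cite{FL,FLS} reads
\begin{equation}\label{GN}
V(f)\leq\frac{p+1}2\Big(\frac{M(f)}{M_*}\Big)^{\frac\alpha d}K(f),
\end{equation}
where $M_*$ is the mass of the radial ground state $Q$. Negative energy requires $M>M_*$, and $(1+\varepsilon)Q$ has negative energy for every $\varepsilon>0$.

Let $G$ be a subgroup of $O(d)$, and let $k(G)\in\mathbb N\cup\{\infty\}$ be the least number of points in the orbit of a non-zero vector. Call $f$ \emph{$G$-symmetric} if, for each $O\in G$, $f\circ O$ is a constant multiple of $f$ with a constant of modulus one. Set
\[
M_G=k(G)M_*\quad(d=1),\qquad M_G=\frac{\sqrt3}{e}\,k(G)M_*\quad(d\geq2).
\]

\begin{theorem}\label{thmB}
Let $d\geq1$, $1<\alpha<2$, $p=1+\frac{2\alpha}d$ and $M_0<M_G$. There exists $C=C(d,\alpha,G,M_0)$ with the following property. If $u$ is a solution on $[0,T)$ such that $u_0$ is $G$-symmetric, $M(u_0)\leq M_0$ and $E(u_0)<0$, then
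\[
T\leq C\,\frac{M(u_0)}{|E(u_0)|}.
\]
In particular, negative energy forces a finite time of existence for
\begin{enumerate}
\item radial data of any mass, if $d\geq2$;
\item even data with $M(u_0)<2M_*$, if $d=1$;
\item even data with $M(u_0)<\frac{2\sqrt3}eM_*\approx1.27M_*$, if $d\geq2$.
\end{enumerate}
\end{theorem}

\begin{remark}
No spatial moment is assumed in Theorem \ref{thmB}. The first case removes the infinite-time alternative of \cite{BHL}. In the plane the theorem also applies to vortices $e^{in\theta}f(r)$ of any mass, and to data with the symmetry of the square lattice and mass below $2.54M_*$.
\end{remark}

Collapse has the following effect on the discrete model.

\begin{corollary}\label{cor}
Assume the hypotheses of Lemma \ref{lwp} and those of either theorem. Then $T_e<\infty$, $K(u(t))\to\infty$ as $t\to T_e-$, and the global solutions of \eqref{deq} satisfy
\[
\lim_{h\to0}\int_0^{T_e}\|u_h(t)\|_\infty^{p-1}dt=\infty .
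\]
\end{corollary}

The theorems follow from inequalities at a fixed time. For $R>0$ and $1\leq n\leq\infty$, let
\[
\rho(x)=(R^2+|x|^2)^{\frac12},\qquad w_n=\Big(\frac{\rho}{1+\rho/n}\Big)^m,\qquad Y_n(f)=\int w_n|f|^2,\qquad X(f)=Y_\infty(f)^{\frac1m}.
\]
Thus $w_\infty=\rho^m$. Write $H=(-\Delta)^{\frac\alpha2}$. For a smooth real vector field $g$, a smooth real function $w$, and $f\in C_c^\infty$, put $\Lambda_g=g\cdot\nabla+\frac12\dv g$ and
\[
A_g(f)=\langle-i\Lambda_gf,f\rangle=\im\int\bar f\,g\cdot\nabla f,\qquad
S_g(f)=\langle[H,\Lambda_g]f,f\rangle,\qquad
J_w(f)=\langle i[H,w]f,f\rangle .
\]
Then $A=A_x$ and $S_x=\alpha K$. Call $g$ \emph{admissible} if $|\partial^\kappa g|\leq C_\kappa\rho^{1-|\kappa|}$ for every multi-index $\kappa$.

\begin{proposition}\label{cont}
Let $f\in C_c^\infty$ and $N^\alpha=K(f)+R^{-\alpha}M(f)$. For admissible $g$,
\[
|S_g(f)|\lesssim N^\alpha,\qquad|A_g(f)|\lesssim X(f)N,
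\]
with constants that depend on $g$ only through the $C_\kappa$. If $m<d+2\alpha$, then
\[
|J_{w_n}(f)|\lesssim Y_n(f)^{\frac1\alpha}N^{\alpha-1}\quad\text{uniformly in }1\leq n\leq\infty .
\]
\end{proposition}

By polarization and density, $S_g$ and $J_{w_n}$ with $n<\infty$ extend continuously to $H^{\frac\alpha2}$, and $A_g$ and $J_{\rho^m}$ extend to $\Sigma$. If $g$ is admissible and bounded, then $\Lambda_g:H^{\frac12}\to H^{-\frac12}$ by interpolation, so $A_g$ extends to $H^{\frac12}$. The next proposition compares velocity with momentum.

\begin{proposition}\label{propA}
Suppose $m<d+2\alpha$ and let $\varepsilon>0$. There exists $C_\varepsilon$, independent of $R$, such that if $0\neq f\in\Sigma$, $X=X(f)$ and $N^\alpha\geq\max\{K(f),C_\varepsilon R^{-\alpha}M(f)\}$, then
\begin{equation}\label{two}
|A(f)|\leq2XN,\qquad
\frac{J_{\rho^m}(f)}{m\alpha X^{m-1}N^{\alpha-1}}-\frac{A(f)}{XN}\leq2(\gamma_\alpha+\varepsilon).
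\end{equation}
\end{proposition}

For the mass-critical power we use the bounded admissible field
\begin{equation}\label{field}
g(x)=\frac{x}{(1+\rho(x)^\alpha)^{1/\alpha}} .
\end{equation}

\begin{proposition}\label{propB}
Let $p=1+\frac{2\alpha}d$ and $M_0<M_G$. There exist $c_0,C_0>0$, independent of $R$, such that every $G$-symmetric $f\in H^{\frac\alpha2}$ with $0<M(f)\leq M_0$ satisfies, for $g$ as in \eqref{field},
\begin{equation}\label{coer}
S_g(f)-\frac{p-1}{p+1}\int|f|^{p+1}\dv g
\leq2\alpha E(f)-c_0\frac{|A_g(f)|^\alpha}{M(f)^{\alpha-1}}+C_0M(f)+C_0R^\alpha V(f).
\end{equation}
\end{proposition}

The parameter $R$ will be large in Proposition \ref{propA} and small in Proposition \ref{propB}.

\section{Finite-time blow-up.}\label{s4}

In this section Propositions \ref{cont}--\ref{propB} are assumed. We first justify the moment identities. They are meant in integrated form.

\begin{lemma}\label{ident}
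Let $u$ be a solution on $[0,T)$.
\begin{enumerate}
\item If $g$ is admissible and bounded, then
\begin{equation}\label{locvir}
\frac d{dt}A_g(u)=S_g(u)-\frac{p-1}{p+1}\int|u|^{p+1}\dv g .
\end{equation}
\item If $m<d+2\alpha$ and $u_0\in\Sigma$, then $u$ is locally bounded in $\Sigma$, the identity \eqref{virial} holds, and
\begin{equation}\label{moment}
\frac d{dt}X(u)^m=J_{\rho^m}(u).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F(u)=|u|^{p-1}u$. The description of $H^{\frac\alpha2}$ by first differences gives $\|F(f)\|_{H^{\alpha/2}}\lesssim\|f\|_\infty^{p-1}\|f\|_{H^{\alpha/2}}$. Hence $F(u)\in L^1_{loc}([0,T);H^{\frac\alpha2})$. The function $u_\varepsilon=e^{\varepsilon\Delta}u$ is absolutely continuous in time with values in every $H^s$, and
\[
\frac d{dt}A_g(u_\varepsilon)=S_g(u_\varepsilon)-2\re\langle\Lambda_gu_\varepsilon,e^{\varepsilon\Delta}F(u)\rangle .
\]
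Integrate in time and let $\varepsilon\to0$. This is allowed because $S_g$ is continuous on $H^{\frac\alpha2}$ and $\Lambda_g$ maps $H^{\frac12}$ to $H^{-\frac12}$. For $f\in H^\infty$, integration by parts gives
\[
2\re\langle\Lambda_gf,F(f)\rangle=\frac{p-1}{p+1}\int|f|^{p+1}\dv g .
\]
The same identity holds for $f\in H^{\frac\alpha2}\cap L^\infty$. Indeed, $F(e^{\varepsilon\Delta}f)$ is bounded in $H^{\frac\alpha2}$ and tends to $F(f)$ in $L^2$, so it converges in $H^{\frac12}$. This proves \eqref{locvir}.

For $n<\infty$, the same regularization gives $\frac d{dt}Y_n(u)=J_{w_n}(u)$, since $\re\langle w_nu,iF(u)\rangle=0$. By Proposition \ref{cont}, $\frac d{dt}Y_n\leq CY_n^{1/\alpha}$ on each compact time interval, with $C$ independent of $n$. Monotone convergence shows that $u$ is locally bounded in $\Sigma$. The forms $J_{w_n}$ are uniformly bounded on $\Sigma$ and converge to $J_{\rho^m}$ on the dense subspace $C_c^\infty$. They therefore converge at every point of $\Sigma$, and dominated convergence gives \eqref{moment}.

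Finally, let $g_n(x)=x\psi(x/n)$, where $\psi\in C_c^\infty$ equals $1$ near the origin. These fields are admissible uniformly in $n$. By the same density argument, $A_{g_n}\to A$ and $S_{g_n}\to\alpha K$ pointwise on $\Sigma$, with uniform bounds. Passing to the limit in \eqref{locvir} gives $\frac d{dt}A=\alpha K-\frac{d(p-1)}{p+1}V$, which is \eqref{virial}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Suppose $T=\infty$. Since $\delta>\delta_\alpha=m\alpha\gamma_\alpha^2$, we can fix $\varepsilon>0$ such that
\[
\theta:=\frac{\alpha(\gamma_\alpha+\varepsilon)^2}{\delta}<\frac1m .
\]
Define $Z(t)=-A(u(t))$ and
\[
N(t)^\alpha=K(u(t))+\frac{d(p-1)}\delta|E| .
\]
Choose $R$ so large that $C_\varepsilon R^{-\alpha}M\leq d(p-1)|E|/\delta$. Then Proposition \ref{propA} applies to $u(t)$ and $N(t)$ for all $t$. By \eqref{virial},
\begin{equation}\label{Zprime}
Z'=\delta N^\alpha\geq d(p-1)|E| .
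\end{equation}
Thus $Z\geq1$ on some interval $[t_0,\infty)$. On that interval put $X=X(u(t))$ and
\[
a=\frac Z{XN}>0,\qquad v=\frac{X'}{\alpha N^{\alpha-1}} .
\]
By \eqref{moment} and \eqref{two}, $a+v\leq2(\gamma_\alpha+\varepsilon)$ almost everywhere. Hence
\[
av\leq a\big(2(\gamma_\alpha+\varepsilon)-a\big)\leq(\gamma_\alpha+\varepsilon)^2,
\]
and so
\[
\frac{X'}X=\alpha\,av\,\frac{N^\alpha}Z\leq\theta\,\frac{Z'}Z .
\]
It follows that $X\leq CZ^\theta$ on $[t_0,\infty)$. Now \eqref{Zprime} and the first inequality in \eqref{two} give
\[
Z'\geq\delta\Big(\frac Z{2X}\Big)^\alpha\geq cZ^{\alpha(1-\theta)} .
\]
Since $\alpha(1-\theta)>\alpha(1-\frac1m)=1$, no positive function satisfies this inequality on $[t_0,\infty)$. This contradiction proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
By uniqueness, $u(t)$ is $G$-symmetric for all $t$. The scaling $u\mapsto\lambda^{\frac d2}u(\lambda x,\lambda^\alpha t)$ preserves the equation, the symmetry, $M$ and $T|E|$. We may therefore assume $2\alpha E=-(C_0+2)M$, and it suffices to bound $T$ by a constant.

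Let $T'<T$. Choose $R$ so small that $C_0R^\alpha V(u(t))\leq M$ on $[0,T']$. By \eqref{locvir} and \eqref{coer}, the function $z=A_g(u)/M$ satisfies
\[
z'\leq-1-c_0|z|^\alpha\quad\text{on }[0,T'] .
\]
Consequently
\[
T'\leq\int_\R\frac{dz}{1+c_0|z|^\alpha}.
\]
The integral is finite because $\alpha>1$, and it does not depend on $R$ or $T'$. The three special cases correspond to $G=O(d)$, for which $k(G)=\infty$ when $d\geq2$, and to $G=\{\pm I\}$, for which $k(G)=2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Only the last assertion needs proof. Regard $u_h$ as a step function on $\R^d$. It then solves \eqref{deq} on $\R^d$, where $(-\Delta_h)^{\frac\alpha2}$ has the symbol
\[
\sigma_h(\xi)=\Big(\frac4{h^2}\sum_i\sin^2\frac{h\xi_i}2\Big)^{\frac\alpha2}\leq|\xi|^\alpha .
\]
By subordination to the discrete heat semigroup,
\[
K_h(f):=\int\sigma_h|\hat f|^2=\sum_{y\in h\Z^d}c_h(y)\|f(\cdot+y)-f\|_2^2\quad\text{with }c_h\geq0 .
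\]
This formula gives $K_h(d_hu_0)\leq K_h(u_0)\leq K(u_0)$ and $K_h(F(f))^{\frac12}\leq p\|f\|_\infty^{p-1}K_h(f)^{\frac12}$.

Suppose $\int_0^{T_e}\|u_h\|_\infty^{p-1}dt$ is bounded along a sequence $h\to0$. By Duhamel's formula and Gronwall's inequality, $K_h(u_h)$ is uniformly bounded on $[0,T_e]$. So are $M(u_h)$ and $V(u_h)$, by the discrete conservation laws. For step functions on the grid,
\[
\|f(\cdot+y)-f\|_2^2\lesssim(|y|+h)^\alpha K_h(f).
\]
For $y\in h\Z^d$ this follows from Plancherel's theorem. For other $y$, the left side is a convex combination of its values at the adjacent lattice vectors. Moreover, the equation bounds $\partial_tu_h$ in $L^\infty H^{-s}$ for some $s$.

Hence a subsequence converges in $C([0,T_e];L^2_{loc})$ to a function $\tilde u$. The bound on $V$ gives $F(u_h)\to F(\tilde u)$ in $L^1_{loc}$, so $\tilde u$ satisfies \eqref{eq} with datum $u_0$. By lower semicontinuity, $\tilde u\in L^\infty([0,T_e];H^{\frac\alpha2})$ and $\int_0^{T_e}\|\tilde u\|_\infty^{p-1}dt<\infty$. Gronwall's inequality in $L^2$ gives $\tilde u=u$ on $[0,T_e)$. This contradicts $K(u(t))\to\infty$.
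\end{proof}

\section{Proof of Propositions \ref{cont}--\ref{propB}.}\label{s5}

By density it suffices to take $f\in C_c^\infty$. For Proposition \ref{propB} we approximate with radial cutoffs and radial mollifiers, which preserve the symmetry and do not increase the mass. All constants in this section are independent of $R$.

The plan is to cut $f$ into pieces on which the weights are almost affine. For affine weights the forms are Fourier multipliers. Namely, for $y\in\R^d$, $c\in\R$ and a symmetric matrix $B$,
\begin{equation}\label{affine}
\begin{gathered}
A_y(f)=\int y\cdot\xi\,|\hat f|^2,\qquad
J_{c+y\cdot x}(f)=\alpha\int|\xi|^{\alpha-2}\,y\cdot\xi\,|\hat f|^2,\\
S_{y+Bx}(f)=\alpha\int|\xi|^{\alpha-2}\,\xi\cdot B\xi\,|\hat f|^2 .
\end{gathered}
\end{equation}
The function $\rho$ is convex and $1$-Lipschitz, and $|\partial^\kappa\rho|\lesssim_\kappa\rho^{1-|\kappa|}$. Let $0<\eta\leq\frac1{10}$. Dependence of a constant on $\eta$ is always shown by a subscript.

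\begin{lemma}\label{part}
There are a locally finite set of points $x_j$ and smooth functions $\chi_j\geq0$, supported in $B(x_j,\eta\rho_j)$ with $\rho_j=\rho(x_j)$, such that
\[
\sum_j\chi_j^2=1,\qquad\sum_j|\nabla\chi_j|^2\lesssim_\eta\rho^{-2}.
\]
Given $0\leq W\in L^1$, they can be chosen, with constants independent of $W$, so that
\begin{equation}\label{thin}
\int W\sum_j\chi_j^{p+1}\geq(1-\eta)\int W .
\end{equation}
\end{lemma}

\begin{proof}
Take a maximal disjoint family of balls $B(x_j,\eta\rho_j/8)$. The balls $B(x_j,\eta\rho_j/2)$ cover $\R^d$, and each point lies in at most $n_d$ of the balls $B(x_j,\eta\rho_j)$, where $n_d$ depends only on $d$. Normalizing bump functions on these balls gives functions $\psi_j$ with all the stated properties except \eqref{thin}.

Let $\omega_j$ be independent and uniformly distributed on $[0,1]$, and set
\[
\chi_j=e^{\lambda\omega_j}\psi_j\Big(\sum_ie^{2\lambda\omega_i}\psi_i^2\Big)^{-\frac12}.
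\]
These functions have the same properties, with a gradient bound that depends on $\lambda$. Fix $x$. At most $n_d$ of the numbers $\lambda\omega_j+\log\psi_j(x)$ are finite. With probability at least $1-n_d^2\lambda^{-\frac12}$, any two of the finite ones differ by at least $\sqrt\lambda$. In that event $\max_j\chi_j(x)^2\geq(1+n_de^{-2\sqrt\lambda})^{-1}$. For large $\lambda=\lambda(\eta)$, the expectation of $\sum_j\chi_j(x)^{p+1}$ is therefore at least $1-\eta$ at every $x$. By Fubini's theorem, some realization satisfies \eqref{thin}.
\end{proof}

Write $f_j=\chi_jf$. Only finitely many $f_j$ are non-zero. Since the $\chi_j$ are real,
\begin{equation}\label{exact}
M(f)=\sum_jM(f_j),\qquad A_g(f)=\sum_jA_g(f_j).
\end{equation}
The non-local forms split up to errors that contain no derivatives of $f$.

\begin{lemma}\label{ims}
We have
\begin{align}
\Big|K(f)-\sum_jK(f_j)\Big|&\lesssim_\eta R^{-\alpha}M(f),\label{imsK}\\
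\Big|S_g(f)-\sum_jS_g(f_j)\Big|&\lesssim_\eta\|\rho^{-\alpha}\nabla g\|_\infty M(f).\label{imsS}
\end{align}
If $m<d+2\alpha$, then uniformly in $1\leq n\leq\infty$,
\begin{equation}\label{imsJ}
\Big|J_{w_n}(f)-\sum_jJ_{w_n}(f_j)\Big|\lesssim_\eta Y_n(f)^{\frac1\alpha}\big(R^{-\alpha}M(f)\big)^{\frac1m}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\rho_+$ and $\rho_-$ be the larger and the smaller of $\rho(x)$ and $\rho(y)$, and put
\[
\mathcal G(x,y)=|x-y|^{2-d-\alpha}\rho_+^{\alpha-2}.
\]
We claim that
\begin{equation}\label{schur}
\text{the kernel }(\rho_+/\rho_-)^s\,\mathcal G\text{ defines a bounded operator on }L^2\text{ if }s<\tfrac d2 .
\end{equation}
Let $\Omega_l=\{2^l\leq\rho<2^{l+1}\}\subset B(0,2^{l+1})$ for $l\in\Z$, and restrict $\mathcal G$ to $\Omega_l\times\Omega_{l'}$ with $l'\leq l$. If $l-l'\leq1$, the operator norm is $O(1)$ by Young's inequality, because $\alpha<2$. Otherwise $|x-y|\simeq2^l$, so $\mathcal G\simeq2^{-ld}$, and the Hilbert--Schmidt norm is $O(2^{-(l-l')d/2})$. Summation in $l-l'$ proves \eqref{schur}.

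Next, let
\[
\Phi(x,y)=1-\sum_j\chi_j(x)\chi_j(y)=\frac12\sum_j\big(\chi_j(x)-\chi_j(y)\big)^2 .
\]
Then $0\leq\Phi\lesssim_\eta|x-y|^2\rho_+^{-2}$. This follows from the gradient bound if $|x-y|\leq\rho_+/2$, and from $\Phi\leq1$ otherwise. Thus
\begin{equation}\label{Phi}
|x-y|^{-d-\alpha}\Phi(x,y)\lesssim_\eta\rho_+^{-\alpha}\mathcal G(x,y).
\end{equation}
If $P$ is the sum of a multiple of the identity and an integral operator with kernel $P(x,y)$, then
\begin{equation}\label{loc}
\langle Pf,f\rangle-\sum_j\langle Pf_j,f_j\rangle=\iint P(x,y)\Phi(x,y)f(y)\overline{f(x)}\,dx\,dy .
\end{equation}

To use this formula, let $\Gamma_\varepsilon(z)=c_{d,\alpha}(\varepsilon^2+|z|^2)^{-\frac{d+\alpha}2}$, where $c_{d,\alpha}$ is the constant in the singular integral for $H$. Replace $H$ by
\[
H_\varepsilon f(x)=\int\Gamma_\varepsilon(x-y)\big(f(x)-f(y)\big)dy .
\]
Since $H_\varepsilon f\to Hf$ uniformly for $f\in C_c^\infty$, it suffices to prove bounds that are uniform in $\varepsilon$. Apart from a multiple of the identity, the operators $H_\varepsilon$, $[H_\varepsilon,\Lambda_g]$ and $[H_\varepsilon,w_n]$ have the respective kernels
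\[
-\Gamma_\varepsilon,\qquad
\big(g(x)-g(y)\big)\cdot\nabla\Gamma_\varepsilon+\tfrac12\big(\dv g(x)+\dv g(y)\big)\Gamma_\varepsilon,\qquad
\big(w_n(x)-w_n(y)\big)\Gamma_\varepsilon,
\]
where $\Gamma_\varepsilon$ and $\nabla\Gamma_\varepsilon$ are evaluated at $x-y$. For the first kernel, \eqref{schur}--\eqref{loc} and $\rho_+\geq R$ give \eqref{imsK}. Since $\rho\leq\rho_+$ on the segment from $x$ to $y$, the second kernel is $O(\|\rho^{-\alpha}\nabla g\|_\infty\,\rho_+^\alpha|x-y|^{-d-\alpha})$. This gives \eqref{imsS}.

For the third kernel we may assume by symmetry that $\rho(y)\leq\rho(x)$. Then $w_n(y)\leq w_n(x)\leq(\rho_+/\rho_-)^mw_n(y)$, so
\[
|w_n(x)-w_n(y)|\,\rho_+^{-\alpha}\leq\Big(\frac{\rho_+}{\rho_-}\Big)^{\frac m2-\alpha}w_n(x)^{\frac12}\,w_n(y)^{\frac12}\rho(y)^{-\alpha}.
\]
The hypothesis on $m$ says that $\frac m2-\alpha<\frac d2$. By \eqref{schur}, the left side of \eqref{imsJ} is therefore at most
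\[
C_\eta\|w_n^{\frac12}f\|_2\,\|\rho^{-\alpha}w_n^{\frac12}f\|_2 .
\]
Now $\rho^{-\alpha}\leq R^{1-\alpha}w_n^{-1/m}$ and $m>2$. By H\"older's inequality, the last norm is at most $R^{1-\alpha}Y_n^{\frac12-\frac1m}M^{\frac1m}$. Since $1-\frac1m=\frac1\alpha$ and $\frac\alpha m=\alpha-1$, this proves \eqref{imsJ}.
\end{proof}

The next lemma controls the error made by replacing a weight with its Taylor polynomial. Its constants do not involve the partition.

\begin{lemma}\label{freeze}
Let $f\in C_c^\infty$ be supported in $B(x_0,\ell)$. Let $\varphi$ be a smooth real function or vector field with $|\partial^\kappa\varphi|\leq L\ell^{-|\kappa|}$ on $B(x_0,2\ell)$ for $|\kappa|\leq d+4$. Then
\[
|A_\varphi(f)|\lesssim L\int|\xi||\hat f|^2,\qquad
|J_\varphi(f)|\lesssim\frac L\ell\int|\xi|^{\alpha-1}|\hat f|^2,\qquad
|S_\varphi(f)|\lesssim\frac L\ell\int|\xi|^\alpha|\hat f|^2 .
\]
\end{lemma}

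\begin{proof}
By translation and scaling, assume $x_0=0$ and $\ell=L=1$. The three forms depend only on $\varphi$ near the support of $f$. We may thus cut $\varphi$ off to $B(0,2)$, and then $\int(1+|\xi|)^3|\hat\varphi|\lesssim1$. In Fourier variables $\xi,\zeta$, the kernels of the three forms are bounded by a constant times $|\hat\varphi(\xi-\zeta)|$ times, respectively,
\[
|\xi+\zeta|,\qquad\big||\xi|^\alpha-|\zeta|^\alpha\big|,\qquad|\xi+\zeta|\,\big||\xi|^\alpha-|\zeta|^\alpha\big| .
\]
With $s=1,\ \alpha-1,\ \alpha$ in turn, each of these is at most
\[
C(1+|\xi-\zeta|)(|\xi|+|\zeta|)^s\lesssim(1+|\xi-\zeta|)^3\big(|\xi|^{\frac s2}|\zeta|^{\frac s2}+1\big).
\]
Young's inequality bounds the form by $C\int(|\xi|^s+1)|\hat f|^2$. Finally, $\|\hat f\|_\infty\lesssim\|f\|_2$ by the support condition. Hence at least half of the mass of $\hat f$ lies outside a fixed small ball, and $\int|\hat f|^2\lesssim\int|\xi|^s|\hat f|^2$.
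\end{proof}

Associate with $f$ the positive measure on phase space
\[
d\mu(x,\xi)=\sum_j\delta_{x_j}(dx)\,|\hat f_j(\xi)|^2d\xi .
\]
On the support of $\chi_j$ we have $w_n=(1+O(\eta))w_n(x_j)$. Together with \eqref{imsK}, this gives
\begin{equation}\label{marg}
\int w_n\,d\mu\leq(1+C\eta)Y_n(f),\qquad\int|\xi|^\alpha d\mu\leq K(f)+C_\eta R^{-\alpha}M(f).
\end{equation}

\begin{proof}[Proof of Proposition \ref{cont}]
Take $\eta=\frac1{10}$. Uniformly in $n$, we have $|\partial^\kappa w_n|\lesssim_\kappa w_n\rho^{-|\kappa|}$ and $w_n/\rho\leq w_n^{1/\alpha}$. Apply Lemma \ref{freeze} to $f_j$, with $L\simeq\rho_j$ for $g$ and $L\simeq w_n(x_j)$ for $w_n$. This yields
\[
\sum_j|S_g(f_j)|\lesssim\int|\xi|^\alpha d\mu,\qquad
\sum_j|A_g(f_j)|\lesssim\int\rho|\xi|\,d\mu,\qquad
\sum_j|J_{w_n}(f_j)|\lesssim\int w_n^{\frac1\alpha}|\xi|^{\alpha-1}d\mu .
\]
The proposition follows from H\"older's inequality with exponents $\alpha$ and $m$, together with \eqref{marg}, \eqref{exact} and Lemma \ref{ims}.
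\end{proof}

\begin{proof}[Proof of Proposition \ref{propA}]
Put $r=\rho(x)/X$ and $q=|\xi|/N$. We will choose $\eta$ in terms of $\varepsilon$. Given $\eta$, take $C_\varepsilon$ so large that the error in \eqref{imsK} is at most $\eta N^\alpha$, and the error in \eqref{imsJ} for $n=\infty$ is at most $\eta X^{m-1}N^{\alpha-1}$. Then \eqref{marg} and H\"older's inequality give
\begin{equation}\label{norm}
\int r^md\mu,\quad\int q^\alpha d\mu,\quad\int rq\,d\mu,\quad\int r^{m-1}q^{\alpha-1}d\mu\ \leq\ 1+C\eta .
\end{equation}

On the $j$-th ball, replace the field $x$ by the constant $x_j$, and replace $\rho^m$ by its first-order Taylor polynomial at $x_j$. The remainders satisfy the hypothesis of Lemma \ref{freeze} with $\ell=\eta\rho_j$, and with $L\lesssim\eta\rho_j$ and $L\lesssim\eta^2\rho_j^m$, respectively. Since $\nabla\rho^m=m\rho^{m-2}x$, it follows from \eqref{affine}, \eqref{exact}, \eqref{imsJ} and \eqref{norm} that
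\begin{align*}
\frac{A(f)}{XN}&=\int\frac{x\cdot\xi}{XN}\,d\mu+O(\eta),\\
\frac{J_{\rho^m}(f)}{m\alpha X^{m-1}N^{\alpha-1}}&=\int r^{m-2}q^{\alpha-2}\,\frac{x\cdot\xi}{XN}\,d\mu+O(\eta).
\end{align*}
Because $|x\cdot\xi|/(XN)\leq rq$, the first line gives $|A(f)|\leq(1+C\eta)XN$. The difference of the two lines is at most
\[
\int\big|r^{m-1}q^{\alpha-1}-rq\big|\,d\mu+C\eta .
\]

For $q>0$, write $r^m=\lambda e^s$ and $q^\alpha=\lambda e^{-s}$ with $\lambda>0$ and $s\in\R$. Let $\nu=\frac1\alpha-\frac1m=\frac2\alpha-1$. Then $r^{m-1}q^{\alpha-1}=\lambda e^{\nu s}$ and $rq=\lambda e^{-\nu s}$. By \eqref{const},
\[
\big|r^{m-1}q^{\alpha-1}-rq\big|=2\lambda|\sinh\nu s|\leq2\gamma_\alpha\lambda\cosh s=\gamma_\alpha(r^m+q^\alpha).
\]
By \eqref{norm}, the difference is at most $2\gamma_\alpha+C\eta$. A sufficiently small $\eta$ gives \eqref{two}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propB}]
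Write
\[
\tau=(1+\rho^\alpha)^{-\frac1\alpha},\qquad\beta=1-\tau,\qquad b=\beta x,
\]
so that $g=x-b$. Since $d(p-1)=2\alpha$, the left side of \eqref{coer} equals $2\alpha E(f)-D$, where
\[
D=S_b(f)-\frac{p-1}{p+1}\int|f|^{p+1}\dv b .
\]
We bound $D$ from below in four steps.

\emph{The vector field.} We have $\beta\simeq\min\{1,\rho^\alpha\}\simeq(\rho\tau)^\alpha$. Differentiation gives
\begin{equation}\label{symb}
|\partial^\kappa b|\lesssim_\kappa\beta\rho^{1-|\kappa|},\qquad|\partial^\kappa g|\lesssim_\kappa\beta^{\frac1\alpha}\rho^{-|\kappa|},
\end{equation}
and
\[
\nabla b=\beta I+\tau^{1+\alpha}\rho^{\alpha-2}\,x\otimes x .
\]
Moreover $\tau^{1+\alpha}\rho^\alpha=\tau(1-\tau^\alpha)\leq\alpha\beta$. Hence, with $\beta_j=\beta(x_j)$, there are unit vectors $e_j$ and numbers $s_j\in[0,1]$ such that
\begin{equation}\label{Bj}
\nabla b(x_j)=\beta_j(I+\alpha s_j\,e_j\otimes e_j),\qquad\dv b(x_j)=\beta_j(d+\alpha s_j).
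\end{equation}

\emph{Localization.} Use Lemma \ref{part} with $W=|f|^{p+1}\dv b$. Define
\[
K_j=\int\big(|\xi|^\alpha+\alpha s_j|\xi|^{\alpha-2}(e_j\cdot\xi)^2\big)|\hat f_j|^2\,d\xi\ \geq\ K(f_j).
\]
By \eqref{symb}, the first-order Taylor remainder of $b$ at $x_j$ satisfies the hypothesis of Lemma \ref{freeze} with $L/\ell\lesssim\eta\beta_j$. Also $|\nabla b|\lesssim\rho^\alpha$. Thus \eqref{affine} and \eqref{imsS} give
\begin{equation}\label{kin}
S_b(f)\geq(1-C\eta)\,\alpha\sum_j\beta_jK_j-C_\eta M(f).
\end{equation}
On the support of $\chi_j$ we have $\dv b=(1+O(\eta))\dv b(x_j)$. If $|x_j|<R$, then $\dv b(x_j)\lesssim R^\alpha$. Since $\sum_jV(f_j)\leq V(f)$, \eqref{thin} gives
\begin{equation}\label{pot}
\int|f|^{p+1}\dv b\leq(1+C\eta)\sum_{|x_j|\geq R}\beta_j(d+\alpha s_j)V(f_j)+CR^\alpha V(f).
\end{equation}

\emph{Absorption of the potential energy.} Let $c_1=1$, and let $c_d=\sqrt3/e$ for $d\geq2$. We claim that
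\begin{equation}\label{aniso}
\frac{p-1}{p+1}(d+\alpha s_j)V(f_j)\leq\alpha\Big(\frac{M(f_j)}{c_dM_*}\Big)^{\frac\alpha d}K_j .
\end{equation}
If $d=1$, then $K_j=(1+\alpha s_j)K(f_j)$ and \eqref{aniso} is \eqref{GN}. If $d\geq2$, let $P_j$ be the positive square root of $I+2s_j\,e_j\otimes e_j$. Bernoulli's inequality $(1+2t)^{\frac\alpha2}\leq1+\alpha t$, valid for $t\geq0$, shows that $\int|P_j\xi|^\alpha|\hat f_j|^2\leq K_j$. Apply \eqref{GN} to $(\det P_j)^{\frac12}f_j(P_jx)$ to obtain
\[
(1+2s_j)^{\frac\alpha{2d}}V(f_j)\leq\frac{p+1}2\Big(\frac{M(f_j)}{M_*}\Big)^{\frac\alpha d}K_j .
\]
Now $\frac{p-1}2(d+\alpha s_j)=\alpha(1+\frac{\alpha s_j}d)\leq\alpha e^{\alpha s_j/d}$. The function $e^s(1+2s)^{-\frac12}$ increases on $[0,1]$ to the value $e/\sqrt3$. This proves \eqref{aniso}.

Choose a finite integer $k\leq k(G)$ with $M_0<c_dkM_*$, and put
\[
\vartheta=\Big(\frac{M_0}{c_dkM_*}\Big)^{\frac\alpha d}<1 .
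\]
Each unit vector has $k$ distinct images under $G$, and the same $k$ group elements give separated images of all nearby unit vectors. By compactness, there is $\varepsilon_0>0$ such that every unit vector has $k$ images at mutual distances at least $\varepsilon_0$.

Take $\eta<\varepsilon_0/3$. If $|x_j|\geq R$, then $\rho_j\leq\sqrt2|x_j|$, so the ball $B(x_j,\eta\rho_j)$ has $k$ disjoint images under $G$. Since $|f|$ is $G$-invariant, $M(f_j)\leq M_0/k$ for these $j$. Combining \eqref{kin}, \eqref{pot} and \eqref{aniso}, we find
\begin{equation}\label{D}
D\geq\alpha(1-\vartheta-C\eta)\sum_j\beta_jK_j-C_\eta M(f)-CR^\alpha V(f).
\end{equation}
Fix $\eta$ so small that $1-\vartheta-C\eta>0$. This choice does not depend on $R$ or $f$.

\emph{Control of the virial.} By \eqref{exact}, \eqref{symb}, Lemma \ref{freeze} and H\"older's inequality,
\[
|A_g(f)|\lesssim\int\beta^{\frac1\alpha}|\xi|\,d\mu\leq\Big(\sum_j\beta_jK(f_j)\Big)^{\frac1\alpha}M(f)^{\frac1m}.
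\]
Hence $\sum_j\beta_jK_j\gtrsim M(f)^{1-\alpha}|A_g(f)|^\alpha$. Substituting this into \eqref{D} proves \eqref{coer}.
\end{proof}

\section{Conclusion and future work.}\label{s6}

Negative energy leads to finite-time collapse of the FNLSE without any symmetry when $\delta>\delta_\alpha$, $m<d+2\alpha$ and the $m$-th moment is finite. At the mass-critical power it does so for every $\alpha\in(1,2)$, for all radial data in $d\geq2$ and for even data of moderate mass in every dimension. Where Lemma \ref{lwp} applies, the amplitude of the lattice solutions then becomes unbounded by the collapse time as $h\to0$.

These results stop short of a full analog of Glassey's theorem. First, general non-symmetric data are not treated when $0\leq\delta\leq\delta_\alpha$, and we do not know whether the criterion is true there. By \eqref{virial}, a well-localized traveling wave with velocity $c$ and momentum $\mathcal P$ satisfies $d(p-1)E=c\cdot\mathcal P+\delta K$. A proof at $\delta=0$ would therefore have to exclude waves with $c\cdot\mathcal P<0$. Such waves are impossible for $\alpha=2$, where velocity is proportional to momentum. Second, the condition $m<d+2\alpha$ reflects the tail $|x|^{-d-\alpha}$ that the linear flow creates. When it fails, the $m$-th moment is in general infinite and another measure of the radius is needed.

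On the lattice, Corollary \ref{cor} gives no rate. It would be of interest to show that the amplitude reaches the lattice scale $h^{-\frac\alpha{p-1}}$, and to describe the localized state that remains after the collapse time.

\end{document}
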